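\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[letterpaper, left=3cm, right=3cm, top=2.5cm, bottom=2.5cm]{geometry}

\newtheorem{thm}[equation]{Theorem}
\makeatletter
\let\c@subsection\c@equation
\makeatother
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\SH}{{\mathcal{SH}}}
\newcommand{\DM}{{\mathcal{DM}}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\one}{{\mathbf 1}}
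\newcommand{\Sch}{{\mathbf{Sch}}}
\newcommand{\Sm}{{\mathbf{Sm}}}
\newcommand{\BM}{{\rm BM}}
\newcommand{\MGL}{{\rm MGL}}
\newcommand{\KGL}{{\rm KGL}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\uHom}{\underline{\rm Hom}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Borel--Moore motives at the characteristic]{Borel--Moore motives of
singular schemes at the characteristic and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a perfect field of characteristic $p>0$. We prove that the motives
of smooth $k$-schemes of dimension at most $d$ generate the same localizing
category as the Borel--Moore motives of all $k$-schemes of dimension at most
$d$. The coefficients are the integers, and resolution of singularities is not
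assumed. The proof rests on a purity theorem for mod $p$ motivic cohomology
over valuation rings, and it works over singular base schemes.

It follows that Borel--Moore motives are effective, and that the functors $f_*$
and $f^!$ preserve the dimensional form of effectivity. For odd $p$, we extend
the first statement to all effective motivic spectra. We also show that motivic
cohomology over function fields detects isomorphisms of compact motives, and we
apply this to the motivic cobordism and homotopy $K$-theory of singular schemes.
\end{abstract}
\setcounter{tocdepth}{1}
\maketitle

\tableofcontents

\section{Introduction}\label{sec:Intro}
Over a field which admits resolution of singularities, Voevodsky \cite{Voev}
showed that every scheme $X$ of finite type has an effective geometric motive
with compact supports. For smooth $X$ it is dual to the motive of $X$, up to a
twist. Over a perfect field $k$ of characteristic $p>0$, Gabber's alterations
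give the same results after inverting $p$, by work of Bondarko \cite{Bo}, Kelly
\cite{Kelly}, Riou \cite{Riou} and Cisinski--D\'eglise \cite{CD-2}. Much of the
motivic theory of singular schemes has inherited this alternative. For
instance, the slice spectral sequences of Krishna and Pelaez \cite{KP} require
either resolution of singularities or the inversion of $p$.

Bachmann, Elmanto and Morrow \cite{BEM} have since removed both hypotheses from
the theory of motivic cohomology groups and its spectral sequence to homotopy
$K$-theory. This concerns the pull-back functors $f^*$. The functors $f_*$ and
$f^!$, and with them the duals of motives, present another difficulty: they
depend on what happens at infinity, which one usually studies through a normal
crossing compactification. Recent work at the characteristic, such as
\cite{AHI} and \cite{ASS}, treats objects built from smooth projective
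varieties. It is not known whether the motive of every smooth variety is of
this kind.

The purpose of this paper is to control $f_*$ and $f^!$ for all schemes of
finite type over $k$, with integer coefficients. Let $\DM_k$ be the category of
modules over the motivic cohomology spectrum $H\Z$. For $v: X \to \Spec k$
separated of finite type, let $M(X) = v_!v^!\Z$ be the motive of $X$ and
$M^{\BM}(X) = v_*v^!\Z$ its Borel--Moore motive. Following Voevodsky, let
$d_{\le d}\DM_k$ be the localizing subcategory generated by the motives of
smooth schemes of dimension at most $d$. Our main result is the following.

\begin{thm}\label{thm:Main-1}
Let $k$ be a perfect field of characteristic $p>0$.
\begin{enumerate}
\item
The objects $M^{\BM}(X)$ with $\dim X \le d$ lie in $d_{\le d}\DM_k$ and
generate it as a localizing subcategory. In particular, $M^{\BM}(X)$ is
effective.
\item
If $U$ is smooth of pure dimension $d$, the cone of $M(U) \to M^{\BM}(U)$ lies
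in the localizing subcategory generated by the objects $M(Z)$ and $M(Z)(1)$
with $Z$ smooth of dimension less than $d$.
\item
If $X$ and $Y$ are smooth of dimensions $d$ and $e$, then
$\uHom(M(X), M(Y))(d)$ lies in $d_{\le d+e}\DM_k$.
\end{enumerate}
\end{thm}

The cone in (2) is a shift of the boundary motive of Wildeshaus \cite{Wil}. If
$U$ has a normal crossing compactification, (2) can be read off from the strata
at infinity. Such compactifications are available in dimension at most three
\cite{CP}. As far as we know, each part of the theorem was previously known in
general only after inverting $p$. We prove a version over any base scheme of
finite type in Theorem~\ref{thm:comp}.

In our proof the strata at infinity are replaced by all valuations of the
function field. The Gysin isomorphism is replaced by the following purity
theorem.

\begin{thm}\label{thm:Main-2}
Let $V$ be a valuation ring of characteristic $p$ and rank one, with residue
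field $\kappa$ and value group $\Gamma$. Assume that
$r = \dim_{\F_p} \Gamma/p\Gamma$ is finite, and let
$i: \Spec \kappa \to \Spec V$ be the closed point. Then there is an isomorphism
in $\DM_\kappa$:
\[
i^!(\Z/p) \cong \bigoplus_{a=1}^{r} \big(\Z/p(-a)[-a-1]\big)^{\oplus \binom ra}.
\]
\end{thm}

For a discrete valuation ring, this is the usual formula
$i^!(\Z/p) \cong \Z/p(-1)[-2]$. In general no local uniformization of $V$ is
assumed, and the defect of $V$ does not enter the answer.
Theorem~\ref{thm:purity} covers all finite ranks.

The use of valuation rings in place of resolutions goes back to Zariski. In
$K$-theory and motivic cohomology it was developed in \cite{KST}, \cite{KM},
\cite{EHIK}, \cite{EM} and \cite{BEM}. We rely on the computation in \cite{BEM}
of the mod $p$ motivic cohomology of henselian valuation rings. What we add is
the computation of $i^!(\Z/p)$ as a motive, and the passage from it to
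localizing subcategories.

Our first application is to the slice filtration. The $\delta$-effective
motives of Bondarko and D\'eglise are recalled in Definition~\ref{defn:delta}.
Their behavior under the six operations was studied in \cite{BD} under
hypotheses on resolution or on the coefficients. We write $\eta$ for the Hopf
map.

\begin{thm}\label{thm:Main-3}
Let $k$ be a perfect field of characteristic $p>0$.
\begin{enumerate}
\item
For every morphism $f$ of separated $k$-schemes of finite type, the functors
$f_*$ and $f^!$ preserve $\delta$-effective motives with integer coefficients.
\item
Let $E \in \SH_k$ be effective, and assume that $E[\eta^{-1}] = 0$ if $p = 2$.
Then $v_*v^!E$ is effective for every separated $v: X \to \Spec k$ of finite
type. If $X$ is smooth of dimension $d$, then
$\Sigma^d_T\uHom(\Sigma^\infty_T X_+, E)$ is effective.
\end{enumerate}
\end{thm}

For odd $p$, this applies to the sphere spectrum, and so to the
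Spanier--Whitehead dual of any smooth variety. The condition at $p=2$ holds for
all oriented spectra.

Our second application uses the generation statement in
Theorem~\ref{thm:Main-1}.

\begin{thm}\label{thm:Main-4}
Let $f: X \to Y$ be a morphism of separated schemes of finite type over a
perfect field $k$ of characteristic $p>0$.
\begin{enumerate}
\item
Assume that $X$ and $Y$ are smooth and that
$f^*: H^*(Y_K, \Z(*)) \to H^*(X_K, \Z(*))$ is an isomorphism for every finitely
generated field extension $K/k$. Then $M(X) \to M(Y)$ is an isomorphism.
\item
Assume that $X$ and $Y$ are proper and that $f_K$ induces an isomorphism on
Borel--Moore motivic homology for every such $K$. Then $f$ induces isomorphisms
on motivic cohomology, on $\MGL^{*,*}$ and on $KH_*$.
\end{enumerate}
\end{thm}

In characteristic zero, criteria of this kind follow from duality. Hoyois,
Krishna and {\O}stv{\ae}r \cite{HKrO} used one to prove the stable
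contractibility of the Koras--Russell threefolds.

Resolution of singularities would give more than we obtain. It implies that
$M^{\BM}(X)$ is compact and that the motive of a smooth scheme is dualizable.
We prove neither statement, because the colimits in our argument may be
infinite. Corollary~\ref{cor:dual} reduces both to a K\"unneth formula.

\section{A purity theorem for valuation rings}\label{sec:Purity}
This section collects the properties of the six operations that we need and
proves Theorem~\ref{thm:purity}, which contains Theorem~\ref{thm:Main-2}.

\subsection{Notations and preliminary results}\label{sec:Notn}
We fix a perfect field $k$ of characteristic $p>0$. The category of separated
$k$-schemes of finite type is $\Sch_k$, and $\Sm_k$ consists of the smooth
ones. All other schemes will be quasi-compact and quasi-separated over $\F_p$.

For such a scheme $S$, let $\SH_S$ be the stable $\infty$-category of motivic
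spectra, with unit $\one$. Let $H\Z_S$ be the pull-back of the motivic
cohomology spectrum of $\F_p$. It agrees with the spectrum of
\cite[\S 1.2]{BEM}, and over $k$ it is the zero slice of $\one$ \cite{Levine}.
Let $\DM_S$ be the category of $H\Z_S$-modules and $\Z_S$ its unit. After
inverting $p$, the category $\DM_k$ agrees with that of Voevodsky \cite{HKO};
we shall not use this. We put
$H^n(S, \Z/p(j)) = \Hom_{\DM_S}(\Z_S, \Z_S/p(j)[n])$.

We use the following standard facts. None of them depends on resolution of
singularities.
\begin{enumerate}
\item[(P1)]
The category $\DM_S$ is compactly generated. For $g: W \to S$, the functor
$g_*$ preserves colimits. The presheaf $W \mapsto g_*\Z_W$ satisfies Zariski
descent and turns cofiltered limits with affine transition maps into colimits.
Morphisms out of compact objects have the same continuity property
\cite[App.~C]{Hoyois}.
\item[(P2)]
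For a closed immersion $i$ with quasi-compact open complement $\jmath$, there
are fiber sequences $\jmath_!\jmath^* \to {\rm id} \to i_*i^*$ and
$i_*i^! \to {\rm id} \to \jmath_*\jmath^*$ \cite[App.~C]{Hoyois}.
\item[(P3)]
For $g$ in $\Sch_k$, the functor $g_!$ preserves compact objects and satisfies
base change and the projection formula. There is a map $g_! \to g_*$,
compatible with composition and invertible for proper $g$. If $g$ is smooth of
relative dimension $e$, then $g^! \cong g^*(e)[2e]$. For a closed immersion $i$
of codimension $c$ in $\Sm_k$, one has $i^!\Z \cong \Z(-c)[-2c]$. See \cite{Ay}
and \cite[\S 2.4, \S 4.2]{CD-1}.
\item[(P4)]
Let $\kappa$ be any field. An object of $\SH_\kappa$ is zero if its bigraded
cohomology vanishes on the function field of every connected smooth
$\kappa$-scheme. Connectivity for the homotopy $t$-structure is also detected
on these fields. See \cite[\S 6]{Morel-1}, completed for finite fields by
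\cite{HoKu}.
\end{enumerate}
The facts (P1)--(P3) also hold in $\SH$, with Thom spaces in place of Tate
twists.

A localizing subcategory is a stable full subcategory closed under colimits. We
write $\Loc(\dots)$ for the one generated by a given collection of objects.

\begin{lem}\label{lem:fracture}
Let $\sL$ be a localizing subcategory. If $N/p$ and $N[\tfrac1p]$ lie in $\sL$,
then so does $N$.
\end{lem}
\begin{proof}
The cone of $N \to N[\tfrac1p]$ is $\colim_n N/p^n$, and $N/p^n$ is a finite
extension of copies of $N/p$.
\end{proof}

\subsection{Symbols and residues}\label{sec:Symbols}
For a ring $R$, put $\nu^j(R) = H^j(\Spec R, \Z/p(j))$. A unit $u$ has a class
$(u) \in H^1(\Spec R, \Z(1))$, and we use the same notation for its image in
$\nu^1(R)$. If $R$ is a field, then $\nu^*(R) = K^M_*(R)/p$. The next lemma
extends the theorem of Geisser and Levine \cite{GL} for fields. It is a
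combination of known results.

\begin{lem}\label{lem:hens}
Let $R$ be a henselian valuation ring of characteristic $p$ with fraction field
$K$.
\begin{enumerate}
\item
$H^n(\Spec R, \Z/p(j)) = 0$ unless $n = j \ge 0$.
\item
The ring $\nu^*(R)$ is generated by the classes $(u)$ with $u \in R^\times$,
and $(u)^2 = 0$.
\item
The map $\nu^*(R) \to \nu^*(K)$ is injective.
\end{enumerate}
\end{lem}
\begin{proof}
The groups with $j<0$ vanish because $H\Z_R$ is a zero slice
\cite[\S 1.2]{BEM}. For $j \ge 0$, \cite[Thm.~1.1(5)]{BEM} gives natural
multiplicative equivalences
\[
\Z/p(j)(W) \simeq R\Gamma_{cdh}(W, \Omega^j_{\log})[-j]
\]
for all quasi-compact quasi-separated $\F_p$-schemes $W$. Henselian valuation
rings are points of the $cdh$-topology \cite{GK}. This proves (1) and
identifies $\nu^j(R)$ with the subgroup $\Omega^j_{R,\log}$ of
$\Omega^j_{R/\F_p}$.

The universal unit on $\G_m$ shows that $(u)$ corresponds to $\dlog u$, up to a
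fixed scalar in $\F_p^\times$. For any local $\F_p$-algebra, the group
$\Omega^j_{R,\log}$ is generated by the forms
$\dlog u_1 \wedge \dots \wedge \dlog u_j$ \cite[Thm.~1.2]{Morrow}. This proves
(2).

The module $\Omega^1_{R/\F_p}$ is torsion-free by \cite[Cor.~6.5.21]{GR}, hence
flat. Its exterior powers are therefore torsion-free, which proves (3).
\end{proof}

We also need the classical residue map of a Krull valuation (see \cite{BT} and
\cite{Wad}). Its construction is short in our setting.

\begin{lem}\label{lem:residue}
Let $L$ be a valued field of characteristic $p$ with valuation ring $\sO$,
residue field $\kappa$ and value group $\Delta$. Let
$x_1, \dots, x_r \in L^\times$ be elements whose values form a basis of
$\Delta/p$. Then there is a homomorphism of graded rings
\[
\partial: K^M_*(L)/p \to K^M_*(\kappa)/p \otimes
\textstyle\bigwedge^*_{\F_p}(e_1, \dots, e_r)
\]
such that $\partial\{x_l\} = e_l$, and $\partial\{u\} = \{\bar u\}$ for
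$u \in \sO^\times$.
\end{lem}
\begin{proof}
Since $\Delta$ is torsion-free, $L^\times/p$ is the direct sum of
$\sO^\times/p$ and the span of the $x_l$. This defines $\partial$ in degree
one. As $-1$ is a $p$-th power, $\partial\{-1\} = 0$, and every element of
degree one in the target has square zero.

We must show that $\partial\{a\}\cdot\partial\{1-a\} = 0$ for $a \ne 0,1$. If
$a$ or $1-a$ has positive value, the other reduces to $1$ and its image is
zero. If both are units, we use the Steinberg relation in $\kappa$. If $a$ has
negative value, then $1-a = -a(1-a^{-1})$, so that
$\partial\{1-a\} = \partial\{a\}$.
\end{proof}

\subsection{The purity isomorphism}\label{sec:Pur-iso}
Let $V$ be a valuation ring of characteristic $p$ and finite positive rank,
with residue field $\kappa$. Let $\fp$ be the largest non-maximal prime ideal.
Then $\jmath: \Spec V_\fp \to \Spec V$ is the open complement of the closed
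point $i: \Spec \kappa \to \Spec V$. The group
$\Delta = V_\fp^\times/V^\times$ is the value group of $V/\fp$. We assume that
$\Delta/p$ has finite dimension $r$, and we choose
$x_1, \dots, x_r \in V_\fp^\times$ lifting a basis.

Put $N = i^!(\Z_V/p)[1]$. By (P2) there is a fiber sequence
\begin{equation}\label{eqn:loc}
\Z_V/p \to \jmath_*(\Z_{V_\fp}/p) \to i_*N.
\end{equation}
For a subset $I = \{l_1 < \dots < l_a\}$ of $\{1, \dots, r\}$, put
$x_I = (x_{l_1}) \cdots (x_{l_a}) \in H^a(\Spec V_\fp, \Z(a))$. Multiplication
by $x_I$ gives the first map in
\[
\Z_V/p(-a)[-a] \to \jmath_*(\Z_{V_\fp}/p) \to i_*N.
\]
Let $\phi_I: \Z_\kappa/p(-a)[-a] \to N$ be adjoint to the composite.

\begin{thm}\label{thm:purity}
The map
\[
\phi = (\phi_I): \bigoplus_{I \neq \emptyset} \Z_\kappa/p(-|I|)[-|I|] \to
i^!(\Z_V/p)[1]
\]
is an isomorphism in $\DM_\kappa$. In particular, $i^!(\Z_V/p) = 0$ if $\Delta$
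is $p$-divisible.
\end{thm}
\begin{proof}
By (P4), it is enough to show that $\phi$ is an isomorphism on the cohomology
of the function field $\kappa'$ of any connected smooth $\kappa$-scheme. A
dense open subset of that scheme is standard smooth. By lifting its equations,
we make it the special fiber of a smooth affine $V$-scheme $W$. Let $V'$ be the
henselization of $W$ at the generic point $w$ of the special fiber.

Near $w$, the scheme $W$ is \'etale over some $\A^n_V$. The local ring of
$\A^n_V$ at the generic point of its special fiber is the Gauss valuation ring.
It follows that $V'$ is a henselian valuation ring with residue field $\kappa'$
and with the same value group as $V$ \cite[Tags 0ASJ, 0ASK]{Stacks}. Hence
$R = V' \otimes_V V_\fp$ is the localization of $V'$ at its largest non-maximal
prime $\fp'$, and $R^\times/V'^\times = \Delta$. The ring $R$ is again a
henselian valuation ring, since a coarsening of a henselian valuation is
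henselian.

We evaluate \eqref{eqn:loc} on the affine Nisnevich neighborhoods of $w$ and
pass to the colimit, using (P1). By Lemma~\ref{lem:hens}(1) and (3), the
cohomology of $N(j)$ on $\kappa'$ is concentrated in degree $j$, where it
equals $\nu^j(R)/\nu^j(V')$. The cohomology of the source of $\phi(j)$ is also
concentrated in degree $j$. So we have to prove that
\begin{equation}\label{eqn:phi}
\phi: \bigoplus_{I \ne \emptyset} \nu^{j-|I|}(\kappa') \to \nu^j(R)/\nu^j(V')
\end{equation}
is bijective for each $j$.

The reduction map $\nu^*(V') \to \nu^*(\kappa')$ is onto because units lift.
The definition of $\phi_I$ by adjunction shows that $\phi_I(\alpha)$ is the
class of $\tilde\alpha \cdot x_I$, for any lift $\tilde\alpha$ of $\alpha$.

Every unit of $R$ is a product of a unit of $V'$, a monomial in the $x_l$ and a
$p$-th power. Lemma~\ref{lem:hens}(2) then gives
$\nu^*(R) = \sum_I \nu^*(V') \cdot x_I$, where the sum includes
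$I = \emptyset$. Hence \eqref{eqn:phi} is surjective.

For injectivity, let $L$ be the residue field of $R$. It has the valuation ring
$V'/\fp'$, with residue field $\kappa'$ and value group $\Delta$. By
Lemma~\ref{lem:residue} we get a ring homomorphism
\[
\nu^*(R) \to K^M_*(L)/p \xrightarrow{\partial}
\nu^*(\kappa') \otimes \textstyle\bigwedge^*(e_1, \dots, e_r).
\]
Its restriction to $\nu^*(V')$ is the reduction map, because this holds on the
generators $(u)$. It therefore sends
$\sum_{I \ne \emptyset} \tilde\alpha_I x_I$ to
$\sum_{I \ne \emptyset} \alpha_I \otimes e_I$, and it sends $\nu^*(V')$ into
$\nu^*(\kappa') \otimes 1$. If the first sum lies in $\nu^*(V')$, all
$\alpha_I$ must vanish.
\end{proof}

\section{The dimension filtration for singular schemes}\label{sec:Dim}
Fix $S \in \Sch_k$. We define two filtrations of $\DM_S$, one by cohomology
with compact supports and one by ordinary cohomology, and prove that they
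coincide. Theorem~\ref{thm:Main-1} will follow.

\subsection{The two filtrations}\label{sec:Two}
For $g: W \to S$, put $h(W) = g_*\Z_W \in \DM_S$. If $g$ is in $\Sch_k$, put
$h_c(W) = g_!\Z_W$. We write $h(R)$ for $h(\Spec R)$.

\begin{defn}\label{defn:AB}
For $m \in \Z$, let
\begin{align*}
\sA_m(S) &= \Loc\big(h_c(W)(-a) \ : \ W \in \Sch_k, \ a \ge 0, \
\dim W + a \le m\big), \\
\sB_m(S) &= \Loc\big(h(W)(-a) \ : \ W \in \Sm_k, \ a \ge 0, \
\dim W + a \le m\big).
\end{align*}
In both cases $W \to S$ is an arbitrary $k$-morphism.
\end{defn}

We omit $S$ when no confusion can arise. Both categories are zero for $m<0$,
and $\sA_m$ is generated by compact objects by (P3).

\begin{lem}\label{lem:strat}
Let $W \to S$ be in $\Sch_k$ with $\dim W \le m$, and let $U \subset W$ be open
and dense.
\begin{enumerate}
\item
The cone of $h_c(U) \to h_c(W)$ lies in $\sA_{m-1}$.
\item
If $W$ is smooth over $k$, the cone of $h(W) \to h(U)$ lies in
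$\sB_{m-1}(-1)$.
\item
Let $L/k$ be a field extension with $\trdeg_k L \le m$, not necessarily
finitely generated. For every $k$-morphism $\Spec L \to S$, we have
$h(L) \in \sB_m$.
\end{enumerate}
\end{lem}
\begin{proof}
The cone in (1) is $h_c(W \setminus U)$ by (P2).

For (2), since $k$ is perfect, there are open sets
$U = U_0 \subset \dots \subset U_n = W$ such that each
$Z_l = (U_l \setminus U_{l-1})_{\rm red}$ is smooth and connected. The fiber of
$h(U_l) \to h(U_{l-1})$ is $h(Z_l)(-c)[-2c]$, where $c \ge 1$ and
$\dim Z_l + c \le m$.

For (3), generic smoothness shows that $L$ is the filtered union of its smooth
$k$-subalgebras. They have dimension at most $m$, and the spectra of the
sufficiently large ones map compatibly to $S$. Now apply (P1).
\end{proof}

\subsection{Passage to the Riemann--Zariski space}\label{sec:RZ}
The following proposition takes the place of resolution of singularities. It
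says that the limit of all modifications of a variety satisfies
Lemma~\ref{lem:strat}(2) modulo $p$, as if it were smooth.

\begin{prop}\label{prop:RZ}
Let $Y \to S$ be in $\Sch_k$, with $Y$ integral of dimension $m$ and with
function field $K$. Let $\sL \subset \DM_S$ be a localizing subcategory which
is generated by compact objects and contains $\sB_{m-1}(-1)$. Then the cone of
\[
\colim_{Y'} h(Y')/p \to h(K)/p
\]
lies in $\sL$. Here $Y' \to Y$ runs through the cofiltered system of proper
birational morphisms with $Y'$ integral.
\end{prop}
\begin{proof}
We first show that for every valuation ring $V$ of $K$ with a center on $Y$,
\begin{equation}\label{eqn:stalk}
\cone\big(h(V)/p \to h(K)/p\big) \in \sL.
\end{equation}
The ring $V$ contains $k$, so it has finitely many primes
$0 = \fp_0 \subset \dots \subset \fp_s$, with $s \le m$. The cone in
\eqref{eqn:stalk} is a finite extension of the cones of the maps
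$h(V_{\fp_l})/p \to h(V_{\fp_{l-1}})/p$. Let $\kappa_l$ be the residue field of
$V_{\fp_l}$, and put $\Delta_l = V_{\fp_{l-1}}^\times/V_{\fp_l}^\times$. This is
a subgroup of the value group of $V_{\fp_l}$, and in particular it is
torsion-free. Abhyankar's inequality gives
\[
\dim_{\F_p} \Delta_l/p \ \le \ \dim_\Q (\Delta_l \otimes \Q) \ \le \
m - \trdeg_k \kappa_l.
\]
By Theorem~\ref{thm:purity}, the $l$-th cone is therefore a sum of objects
$h(\kappa_l)/p(-a)[-a]$ with $a \ge 1$ and $\trdeg_k \kappa_l \le m-a$. By
Lemma~\ref{lem:strat}(3), these lie in $\sB_{m-a}(-a) \subset \sB_{m-1}(-1)$.
This proves \eqref{eqn:stalk}.

Let $Q: \DM_S \to \DM_S$ be the Bousfield localization with kernel $\sL$. It
preserves colimits because $\sL$ is generated by compact objects. For a compact
object $C$, let $\Phi_C(N)$ be the mapping spectrum from $C$ to $QN$. Each
$\Phi_C$ preserves colimits, and $N \in \sL$ if and only if $\Phi_C(N) = 0$ for
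all $C$. Fix one such functor $\Phi$.

For each $Y'$, define a presheaf of spectra on the open subsets of $Y'$ by
\[
\sG_{Y'}(W) = \Phi\big(\cone(h(W)/p \to h(W \times_{Y'} \Spec K)/p)\big).
\]
By (P1), it is a Zariski sheaf, and its stalk at $y$ is
$\Phi(\cone(h(\sO_{Y',y})/p \to h(K)/p))$.

Let $\mathfrak Y = \lim_{Y'} Y'$ be the Riemann--Zariski space of $Y$. It is a
spectral space whose points are the valuation rings $V$ of $K$ with a center on
$Y$. Each such $V$ is the union of the local rings of its centers on the $Y'$.
The generizations of $V$ are its localizations, so $\mathfrak Y$ has Krull
dimension at most $m$.

Let $\sG$ be the colimit of the inverse images of the sheaves $\sG_{Y'}$ on
$\mathfrak Y$. Sections and stalks commute with cofiltered limits of spectral
spaces. Thus
\[
\sG(\mathfrak Y) = \colim_{Y'} \sG_{Y'}(Y'), \qquad
\sG_V = \Phi\big(\cone(h(V)/p \to h(K)/p)\big).
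\]
All stalks vanish by \eqref{eqn:stalk}. Sheaves on a spectral space of finite
Krull dimension are hypercomplete \cite[Thm.~3.12]{CM}, so $\sG = 0$. Hence
$\Phi$ kills the cone in the proposition. As $\Phi$ was arbitrary, that cone
lies in $\sL$.
\end{proof}

\subsection{The comparison theorem}\label{sec:Comp}
For $U \to S$ in $\Sch_k$, let $\partial(U)$ denote the cone of
$h_c(U) \to h(U)$.

\begin{thm}\label{thm:comp}
For every $S \in \Sch_k$ and every $m$, we have $\sA_m(S) = \sB_m(S)$.
Moreover, if $U \to S$ is a morphism with $U$ smooth over $k$ of pure dimension
$m$, then
\[
\partial(U) \in \Loc\big(\sA_{m-1}(S), \ \sA_{m-1}(S)(-1)\big).
\]
\end{thm}
\begin{proof}
We use induction on $m$, the case $m<0$ being trivial. Put
\[
\sL = \Loc\big(\sA_{m-1}, \sA_{m-1}(-1)\big) =
\Loc\big(\sB_{m-1}, \sB_{m-1}(-1)\big).
\]
The first description shows that $\sL$ is generated by compact objects. Call a
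map an $\sL$-equivalence if its cone lies in $\sL$.

The category $\sL$ is contained in both $\sA_m$ and $\sB_m$. It contains every
generator in Definition~\ref{defn:AB} for which $\dim W < m$. By (P2), we have
$h_c(W) = h_c(W_{\rm red})$. So Lemma~\ref{lem:strat}(1) and generic smoothness
show that $\sA_m$ is generated by $\sL$ and the objects $h_c(U)$ with $U$
smooth and connected of dimension $m$. The category $\sB_m$ is generated by
$\sL$ and the objects $h(U)$ for the same $U$. Both assertions will therefore
follow once we show that $\partial(U) \in \sL$ for such a $U$.

Let $K$ be the function field of $U$. By Nagata's theorem, $U$ is a dense open
subscheme of an integral scheme $Y$ which is proper over $S$. By
Lemma~\ref{lem:fracture}, we may treat $\partial(U)/p$ and
$\partial(U)[\tfrac1p]$ separately.

For the first, consider the maps
\begin{equation}\label{eqn:chain}
h_c(U) \to h_c(Y) = h(Y) \to \colim_{Y'} h(Y') \to h(K).
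\end{equation}
The first is an $\sL$-equivalence by Lemma~\ref{lem:strat}(1). Each $Y' \to Y$
is an isomorphism over a dense open set $U_0$, and $h_c(U_0)$ maps compatibly
to $h(Y)$ and to $h(Y')$ by $\sL$-equivalences. So the second map is an
$\sL$-equivalence. The third is one modulo $p$, by Proposition~\ref{prop:RZ}.
The composite \eqref{eqn:chain} also factors as $h_c(U) \to h(U) \to h(K)$.
Here the second map is an $\sL$-equivalence by Lemma~\ref{lem:strat}(2) and
(P1). We conclude that $\partial(U)/p \in \sL$.

After inverting $p$ we use the usual argument with alterations, as in
\cite{Bo}. By Temkin's theorem \cite[\S 1.2]{Temkin}, there is a proper
surjective morphism $q: Y_1 \to Y$, with $Y_1$ connected and smooth over $k$,
which is generically \'etale of degree $p^n$ for some $n \ge 0$. Choose a dense
open set $U_0 \subset U$ over which $q$ is finite \'etale, and put
$U_1 = q^{-1}(U_0)$. Both maps in
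$h_c(U_1) \to h_c(Y_1) = h(Y_1) \to h(U_1)$ are $\sL$-equivalences by
Lemma~\ref{lem:strat}. So $\partial(U_1) \in \sL$.

Over $U_0$, the unit and counit give maps $\Z \to q_*\Z = q_!q^!\Z \to \Z$.
Their composite lies in $H^0(U_0, \Z(0)) = \Z$. It equals $p^n$, as one sees on
a connected finite \'etale cover which splits $q$. Thus $\Z_{U_0}[\tfrac1p]$ is
a retract of $q_*\Z_{U_1}[\tfrac1p]$. Applying the transformation
$g_! \to g_*$ for $g: U_0 \to S$, we find that $\partial(U_0)[\tfrac1p]$ is a
retract of $\partial(U_1)[\tfrac1p]$, and so lies in $\sL$. Finally, the outer
maps in
\[
h_c(U_0) \to h_c(U) \to h(U) \to h(U_0)
\]
are $\sL$-equivalences by Lemma~\ref{lem:strat}. Hence
$\partial(U)[\tfrac1p] \in \sL$.
\end{proof}

\begin{cor}\label{cor:push}
For every $f: S \to S'$ in $\Sch_k$, we have
$f_*\sA_m(S) \subset \sA_m(S')$.
\end{cor}
\begin{proof}
The functor $f_*$ preserves colimits and sends the generators of $\sB_m(S)$ to
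generators of $\sB_m(S')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main-1}]
Take $S = \Spec k$. If $W$ is smooth of pure dimension $t$, then
$M(W) = h_c(W)(t)[2t]$ and $M^{\BM}(W) = h(W)(t)[2t]$. By (P2), we may restrict
to smooth connected $W$ in the definition of $\sA_d$. Hence
\begin{align*}
\sA_d(d) &= \Loc\big(M(W)(b) \ : \ W \in \Sm_k, \ b \ge 0, \
\dim W + b \le d\big), \\
\sB_d(d) &= \Loc\big(M^{\BM}(W)(b) \ : \ W \in \Sm_k, \ b \ge 0, \
\dim W + b \le d\big).
\end{align*}
Since $M(W)(b)[2b]$ is a summand of $M(W \times \P^b)$, we get
$\sA_d(d) = d_{\le d}\DM_k$. We also have
$M^{\BM}(W)(b)[2b] = M^{\BM}(W \times \A^b)$. By (P2), the Borel--Moore motive
of any $X \in \Sch_k$ is a finite extension of those of smooth strata. So
$\sB_d(d)$ is generated by the $M^{\BM}(X)$ with $\dim X \le d$. Parts (1) and
(2) now follow from Theorem~\ref{thm:comp}.

For (3), we may assume that $Y$ is connected. Let $v: X \to \Spec k$ be the
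structure map and $g: X \times Y \to X$ the projection. Base change gives
\[
\uHom(M(X), M(Y)) = v_*v^*M(Y) \cong v_*g_!\Z_{X \times Y}(e)[2e].
\]
Since $g_!\Z_{X \times Y} \in \sA_{d+e}(X)$, Corollary~\ref{cor:push} puts this
object in $\sA_{d+e}(k)(e)$. Its twist by $d$ therefore lies in
$\sA_{d+e}(k)(d+e) = d_{\le d+e}\DM_k$.
\end{proof}

\section{Applications I: Effectivity and the slice filtration}\label{sec:App-1}
We now prove Theorem~\ref{thm:Main-3}. The first part follows quickly from
\S~\ref{sec:Dim}. The second requires a passage from motives to motivic
spectra.

\subsection{Effectivity over a base}\label{sec:Delta}
The following definition is that of \cite{BD}, for the dimension function given
by the transcendence degree over $k$.

\begin{defn}\label{defn:delta}
An object of $\DM_S$ is {\sl $\delta$-effective} if it lies in the localizing
subcategory generated by the $h_c(W)(j)$, with $W \to S$ in $\Sch_k$ and
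$j \ge \dim W$.
\end{defn}

\begin{thm}\label{thm:delta}
For every $f: S \to S'$ in $\Sch_k$, the functors $f_*$ and $f^!$ preserve
$\delta$-effective objects.
\end{thm}
\begin{proof}
The $\delta$-effective subcategory is generated by the union of the
$\sA_m(S)(m)$. So the assertion for $f_*$ follows from
Corollary~\ref{cor:push}.

The functors $f_!$ preserve $\delta$-effective objects by definition. By base
change, so do the pull-backs along immersions, and so does
$f^! = f^*(e)[2e]$ for $f$ smooth of relative dimension $e$. Let $i$ be a
closed immersion with complement $\jmath$. By (P2), $i^!$ is the fiber of
$i^* \to i^*\jmath_*\jmath^*$, so the case of $\jmath_*$ gives the assertion
for $i^!$.

Locally on $S$, any $f$ is a closed immersion followed by a smooth morphism.
Hence, for $\delta$-effective $N$, the object $f^!N$ is $\delta$-effective on
the members of a finite open cover of $S$ and on their intersections. By
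Mayer--Vietoris, it is a finite colimit of the extensions by zero of these
restrictions.
\end{proof}

\subsection{From motives to motivic spectra}\label{sec:Spectra}
Let $\SH_{k, \ge 0}$ be the connective part of the homotopy $t$-structure. Its
heart is the category of homotopy modules. The next lemma is a d\'evissage of
the kind used by Bachmann in \cite{Ba-2}.

\begin{lem}\label{lem:devissage}
Let $\Psi: \SH_k \to \SH_k$ be a functor which preserves colimits and vanishes
on all $H\Z$-modules. Assume that
$\Psi(\SH_{k,\ge 0}) \subset \SH_{k, \ge -c}$ for some $c$. Then $\Psi(E) = 0$
whenever $E[\eta^{-1}] = 0$.
\end{lem}
\begin{proof}
The spectrum $H\Z$ is connective, and its zeroth homotopy module is
$\underline K^M_* = \underline K^{MW}_*/\eta$. Here $\underline K^{MW}_*$ is
the unit of the heart \cite{Morel-2}. A homotopy module on which $\eta$ acts as
zero is thus a module over $\tau_{\le 0}H\Z$. It is then an $H\Z$-module, and
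$\Psi$ kills it.

A homotopy module $\pi$ with $\pi[\eta^{-1}] = 0$ is the union of the kernels
of the powers of $\eta$. Each kernel is a finite extension of modules killed by
$\eta$. Since the $t$-structure is compatible with filtered colimits, we get
$\Psi(\pi) = 0$.

Now let $E[\eta^{-1}] = 0$. All homotopy modules of $E$ are of the kind just
treated. It follows that $\Psi(\tau_{\ge n}E)$ is independent of $n$. It is
$(n-c)$-connective for every $n$, hence zero. Finally,
$E = \colim_{n \to -\infty}\tau_{\ge n}E$.
\end{proof}

Recall the fiber sequences $f_qE \to E \to s_{<q}E$ and
$f_{q+1}E \to f_qE \to s_qE$ of the slice filtration. All these functors
preserve colimits. We call $E$ {\sl $q$-effective} if $s_{<q}E = 0$.

\begin{thm}\label{thm:SH}
Let $v: X \to \Spec k$ be in $\Sch_k$, let $q \in \Z$, and let $E \in \SH_k$.
If $p = 2$, assume that $E[\eta^{-1}] = 0$.
\begin{enumerate}
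\item
If $X$ is smooth of dimension $d$, then $\uHom(\Sigma^\infty_TX_+, f_qE)$ is
$(q-d)$-effective.
\item
For arbitrary $X$, the spectrum $v_*v^!f_qE$ is $q$-effective.
\end{enumerate}
\end{thm}
\begin{proof}
After a twist we may take $q = 0$. For (1), put
\[
G = \Sigma^d_T \uHom(\Sigma^\infty_TX_+, -), \qquad
\Psi = s_{<0} \circ G \circ f_0.
\]
Both functors preserve colimits. We have to show that $\Psi(E) = 0$, and we
begin by checking the hypotheses of Lemma~\ref{lem:devissage}.

Since $H\Z$ is effective, every object of $d_{\le n}\DM_k$ is effective as a
spectrum. By Theorem~\ref{thm:Main-1}(3), the spectrum
$G(H\Z \wedge \Sigma^\infty_TY_+)$ is thus effective for all $Y \in \Sm_k$.
Hence $G(H\Z \wedge E')$ is effective for all effective $E'$. Let $N$ be any
$H\Z$-module. The functor $f_0$ is lax monoidal and $f_0H\Z = H\Z$, so $f_0N$
is an $H\Z$-module. It is the colimit of its bar construction, whose terms have
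the form $H\Z \wedge E'$ with $E'$ effective. Therefore $\Psi(N) = 0$.

The functor $f_0$ preserves $\SH_{k,\ge 0}$ by \cite[Prop.~4]{Ba-1}, and then
so does $s_{<0}$. For a function field $K$ over $k$, the scheme $X_K$ has
Nisnevich cohomological dimension at most $d$. By (P4), the functor
$\uHom(\Sigma^\infty_TX_+, -)$ lowers connectivity by at most $d$. As
$\Sigma^d_T$ raises it by $d$, the functor $\Psi$ preserves $\SH_{k,\ge 0}$.
Lemma~\ref{lem:devissage} now proves (1) when $E[\eta^{-1}] = 0$.

Suppose that $p$ is odd. We may replace $E$ by $f_0E$. The group
$K^{MW}_{-1}(\F_p) = W(\F_p)$ has order $4$, so $4\eta = 0$. Hence $p$ is
invertible on $E[\eta^{-1}]$, that is, $(E/p)[\eta^{-1}] = 0$. By the case
already treated, $\Psi(E)/p = 0$.

It remains to prove that $\Psi(E)[\tfrac1p] = 0$. By \cite[Cor.~B.2]{Riou}, the
spectrum $\Sigma^\infty_TX_+[\tfrac1p]$ is dualizable in $\SH_k[\tfrac1p]$. Its
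dual $D$ is compact there, and $D = \colim_{n \to \infty} f_{-n}D$. So $D$ is a
retract of some $f_{-n}D$ with $n \ge 0$, and is $(-n)$-effective.
Consequently $G(E')[\tfrac1p] = \Sigma^d_T D \wedge E'$ is effective for every
$n$-effective $E'$.

Let $J = f_1\one$ be the fiber of $\one \to H\Z$. The cone of
$E \wedge J^{\wedge (l+1)} \to E \wedge J^{\wedge l}$ is an $H\Z$-module for
each $l \ge 0$. Hence $\Psi(E) \cong \Psi(E \wedge J^{\wedge n})$. Since
$E \wedge J^{\wedge n}$ is $n$-effective, this object vanishes after inverting
$p$. This proves (1).

For (2), stratify $X_{\rm red}$ by smooth connected schemes $U$ with trivial
tangent bundle. By (P2), the spectrum $v_*v^!f_0E$ is a finite extension of the
spectra $\Sigma_T^{\dim U}\uHom(\Sigma^\infty_TU_+, f_0E)$. These are effective
by (1).
\end{proof}

Theorems~\ref{thm:delta} and~\ref{thm:SH} together give
Theorem~\ref{thm:Main-3}. The next consequence has no restriction on $p$. For
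motives, and under resolution of singularities, such bounds appear in the work
of Huber and Kahn \cite{HuKa}.

\begin{cor}\label{cor:slices}
Let $v: X \to \Spec k$ be in $\Sch_k$, with $\dim X = d$. For every
$E \in \SH_k$ and $q \in \Z$, the spectrum $N = v_*v^!s_qE$ satisfies
$f_qN = N$ and $f_{q+d+1}N = 0$. In particular, the slice tower of
$M^{\BM}(X)$ is finite, with layers in degrees $0, \dots, d$.
\end{cor}
\begin{proof}
The slice $s_qE$ is $q$-effective and is a module over $s_0\one = H\Z$
\cite{Pelaez}. So $\eta$ acts on it as zero, and Theorem~\ref{thm:SH}(2) gives
$f_qN = N$.

For the second equality, we may assume by stratification that $X$ is smooth and
connected, of dimension $e \le d$, with trivial tangent bundle. For
$Y \in \Sm_k$ and $n \in \Z$ we then have
\[
\Hom\big(\Sigma_T^{q+d+1}\Sigma^\infty_TY_+[n], N\big) =
\Hom\big(\Sigma_T^{q+d+1-e}\Sigma^\infty_T(X \times Y)_+[n], s_qE\big).
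\]
This group is zero because $f_{q+1}s_qE = 0$.
\end{proof}

\section{Applications II: Detection of isomorphisms}\label{sec:App-2}
The previous section used the inclusion $\sB_m \subset \sA_m$ to bound
$f_*$. The opposite inclusion says that the duals of smooth schemes generate
$\DM_k$. We use it here to prove Theorem~\ref{thm:Main-4}. We take
$S = \Spec k$ and write $N^\vee = \uHom(N, \Z)$, so that $h(W) = M(W)^\vee$ for
$W \in \Sm_k$.

\begin{thm}\label{thm:conservative}
The objects $M(W)^\vee(j)$, with $W \in \Sm_k$ and $j \in \Z$, generate $\DM_k$
as a localizing subcategory. A compact object $C \in \DM_k$ is zero if
\[
\Hom_{\DM_K}(C_K, \Z(j)[n]) = 0
\]
for all $n, j \in \Z$ and all finitely generated field extensions $K/k$. This
condition is equivalent to $C^\vee = 0$.
\end{thm}
\begin{proof}
The twists of the categories $\sA_m$ generate $\DM_k$. So the first assertion
follows from Theorem~\ref{thm:comp}.

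By (P1), the displayed groups are the cohomology groups of $C^\vee$ on $K$. By
(P4), they all vanish if and only if $C^\vee = 0$. In that case
\[
\Hom(C, M(W)^\vee(j)[n]) = \Hom(M(W), C^\vee(j)[n]) = 0
\]
for all $W$, $j$ and $n$. Since $C$ is compact, the objects $N$ such that
$\Hom(C, N[n]) = 0$ for all $n$ form a localizing subcategory. By the first
assertion it contains $C$, so $C = 0$.
\end{proof}

For $v: X \to \Spec K$ separated of finite type, the Borel--Moore motivic
homology groups of $X$ are the groups $\Hom_{\DM_K}(v_!\Z_X(j)[n], \Z)$. They
are covariant for proper morphisms.

\begin{proof}[Proof of Theorem~\ref{thm:Main-4}]
For (1), apply Theorem~\ref{thm:conservative} to the cone of $M(X) \to M(Y)$.

For (2), let $v$ and $w$ be the structure maps of $X$ and $Y$. Let
$C \in \SH_k$ be the cone of $w_*\one \to v_*\one$. It is compact because $v$
and $w$ are proper. For every $E \in \SH_k$, the projection formula identifies
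$C \wedge E$ with the cone of $w_*w^*E \to v_*v^*E$.

Take $E = H\Z$. By base change, the hypothesis says that the compact motive
$C \wedge H\Z$ satisfies the condition of Theorem~\ref{thm:conservative}. Hence
$C \wedge H\Z = 0$. The functor $C \wedge -$ then kills every $H\Z$-module $N$,
since $N$ is a retract of $H\Z \wedge N$. A compact spectrum is bounded below,
so Lemma~\ref{lem:devissage} applies to this functor. It gives
$C \wedge E = 0$ whenever $E[\eta^{-1}] = 0$.

Thus $f^*: E^{*,*}(Y) \to E^{*,*}(X)$ is an isomorphism for every such $E$.
This includes the oriented spectra $H\Z$, $\MGL$ and $\KGL$. The last of these
represents $KH$ on $\Sch_k$ by \cite{Cisinski}.
\end{proof}

We close with two criteria for the dualizability problem left open in
\S~\ref{sec:Intro}.

\begin{cor}\label{cor:dual}
The following hold in $\DM_k$.
\begin{enumerate}
\item
A compact object $C$ is dualizable if and only if $C^\vee$ is dualizable.
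\item
For $X \in \Sm_k$, the motive $M(X)$ is dualizable if and only if the K\"unneth
map $h(X) \otimes h(Y) \to h(X \times Y)$ is an isomorphism for every
$Y \in \Sm_k$.
\end{enumerate}
If the condition in {\rm (2)} holds for all smooth $X$, then the Borel--Moore
motive of every object of $\Sch_k$ is compact.
\end{cor}
\begin{proof}
In both parts, the implication from left to right is formal.

For (1), suppose that $C^\vee$ is dualizable. Then $C^{\vee\vee}$ is
dualizable, and hence compact because the unit is compact. The dual of
$C \to C^{\vee\vee}$ is left inverse to the isomorphism
$C^\vee \to C^{\vee\vee\vee}$, so it is an isomorphism. By
Theorem~\ref{thm:conservative}, we get $C \cong C^{\vee\vee}$.

For (2), the K\"unneth map is the canonical map
$M(X)^\vee \otimes N \to \uHom(M(X), N)$ for $N = h(Y)$. Both sides commute
with twists and colimits in $N$. If the map is an isomorphism for all $h(Y)$,
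it is one for all $N$ by Theorem~\ref{thm:conservative}. This means that $M(X)$
is dualizable.

If this holds for all smooth $X$, then each $h(X)$ is compact. The last
assertion follows by stratification.
\end{proof}

\end{document}
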